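\documentclass[reqno,12pt]{amsart}
\usepackage[margin=25truemm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\hb}{\hbar}
\newcommand{\ls}{\lesssim}
\newcommand{\na}{\nabla}
\newcommand{\ep}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\Ga}{\Gamma}
\newcommand{\bt}{\langle t\rangle}
\newcommand{\bs}{\langle\sigma\rangle}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\tr}{\mathfrak{S}^1}
\DeclareMathOperator{\Tr}{Tr}
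\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\newcommand{\step}[1]{\par\smallskip\noindent\underline{\textbf{#1}}\ }
\newcommand{\sub}[1]{\par\smallskip\noindent\textbf{$\blacklozenge$ #1}\ }

\title[Uniform-in-time mean-field limit]{Uniform-in-time mean-field limit and
convergence of scattering states for fermions with Coulomb interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study $N$ fermions in $\R^3$ with the repulsive Coulomb interaction, without
cutoff, in the mean-field regime $\hb\sim N^{-1/3}$. For data of any size, we prove
that the dynamics, corrected by the many-body Coulomb phase, converges to the
Vlasov--Poisson dynamics uniformly in $t\in\R$. In particular, the $N$-body
scattering states converge to the modified scattering states of the Vlasov--Poisson
equation. If the Vlasov density decays at the free rate, as it does for small
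coupling, the convergence rate is algebraic. In that case the uncorrected
approximation is valid up to times $\exp(N^c)$, and for Fermi seas it is valid in trace
norm. We also show that Hartree--Fock theory fails as $t\to\infty$ for every fixed
$N$. The proof has three parts: trace-norm commutator estimates for the Coulomb
potential, an estimate for phase-corrected wave operators that is uniform in $N$, and
a stability estimate that grows only polynomially in time.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Setup of the problem}
Let $N\ge2$ and $(2\pi\hb)^3N=1$. On $\CH_N=\bigwedge^NL^2(\R^3)$ we consider
\begin{equation}\label{eq:H}
H_N=\frac12\sum_{j=1}^NP_j^2+W,\qquad W=\frac1N\sum_{j<k}w(x_j-x_k),\qquad
w(x)=\frac{\lambda}{|x|},
\end{equation}
where $P_j=-i\hb\na_{x_j}$ and $\lambda>0$. A \emph{state} is a nonnegative operator
$\Ga_N$ on $\CH_N$ of trace one. It evolves by
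$\Ga_N(t)=e^{-itH_N/\hb}\Ga_Ne^{itH_N/\hb}$. The expected limit as $N\to\infty$ is the
Vlasov--Poisson equation
\begin{equation}\label{eq:VP}\tag{VP}
\partial_tf+v\cdot\na_xf-(\na w*\rho)\cdot\na_vf=0,\qquad \rho=\int_{\R^3}f\,dv,\qquad
f(0)=f_0 .
\end{equation}

For regular interactions, the Vlasov equation was derived from fermionic dynamics in
\cite{NS,Spohn}, and the Hartree--Fock equation in \cite{EESY,BPS,BJPSS}. For the
Coulomb potential, the derivation in \cite{PRSS} assumes a commutator bound on the
Hartree--Fock solution, and the one in \cite{CLL} uses an $N$-dependent cutoff. The
paper \cite{CLS} treats $|x|^{-a}$ with $a<1/2$, and reaches $a=1$ with a cutoff or on
a vanishing time scale. These are finite-time results. The error in \cite{BPS}, for
instance, is doubly exponential in $t$. Estimates that are uniform in time are known
for bosons with fixed $\hb$ and short-range interactions \cite{DL}.

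The long-time theory of the effective equations is more complete. Small solutions of
\eqref{eq:VP} disperse \cite{BD} and exhibit modified scattering \cite{CK,IPWW}; for
the Hartree--Fock equation see \cite{KLYY}. For short-range interactions, the
semi-classical limit of the Hartree equation has been carried to $t=\infty$
\cite{HH,Smith}; see also \cite{Strong}. Hadama \cite{Hadama} proved decay of the
Hartree density, uniformly in $\hb$, for smooth interactions with a Coulomb tail. All
of these works start from a one-particle equation.

In this paper we ask \emph{whether the mean-field limit for \eqref{eq:H} itself holds
uniformly in time}, and we prove that it does. We know of no earlier result of this
kind for fermions in this scaling, even for smooth interactions.

\subsection{Main result}
For $z=(q,p)\in\R^6$ let
$\varphi_z(x)=(\pi\hb)^{-3/4}e^{-|x-q|^2/(2\hb)}e^{ip\cdot x/\hb}$. For a bounded
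function $a$ on $\R^6$ set
\[
\Op(a)=N\int a(z)|\varphi_z\rangle\langle\varphi_z|\,dz,\qquad
\mu[a]=\frac1N\sum_{j=1}^N\Op(a)_j .
\]
Thus $\mu[a]$ is the empirical average of $a$ over the particles. We write
$\EE_\Ga B=\Tr(\Ga B)$ and $\|B\|_\Ga=(\EE_\Ga B^*B)^{1/2}$. The distance from a state
to a probability density is
\[
d(\Ga,f)=\sup\Big\{\Big\|\mu[a]-\int af\Big\|_\Ga:\ a\in C^1(\R^6;\R),\
\|a\|_{W^{1,\infty}}\le1\Big\}.
\]
It controls both the bias and the variance of $\mu[a]$, so it measures propagation of
chaos. With $K=\frac12\sum_j(P_j^2+x_j^2)$, our assumptions are
\begin{gather}
0\le f_0\le1,\qquad \int f_0=1,\qquad \supp f_0\subset\{|z|\le R_0\},
\label{eq:A}\tag{\textbf{A}}\\
\ep_N:=d(\Ga_N,f_0)+\hb\to0,\qquad \sup_N N^{-1}\EE_{\Ga_N}K<\infty .
\label{eq:B}\tag{\textbf{B}}
\end{gather}
Under \eqref{eq:A}, equation \eqref{eq:VP} has a unique global weak solution whose
support is bounded on bounded time intervals \cite{LP,Loeper}. Its field is
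log-Lipschitz, and $f$ is transported by the resulting measure-preserving flow.

\begin{example}
Slater determinants satisfy \eqref{eq:B} if they obey the bound on $K$ and their
one-particle Husimi functions converge weakly to $f_0$. Every $f_0$ satisfying
\eqref{eq:A} admits states with $\ep_N\ls N^{-1/6}$. See Lemma \ref{lem:examples}.
\end{example}

Since the gas expands, we observe it through the lens transform (see \cite{Tao}). Put
$\bt=(1+t^2)^{1/2}$ and
\[
(\CL(t)\Psi)(x)=\bt^{3N/2}e^{-it|x|^2/(2\hb)}\Psi(\bt x),\qquad
h(t,q,p)=f\Big(t,\bt q,\frac{p+tq}{\bt}\Big).
\]
Let $\varrho=\int h\,dp$, $E=-\na w*\varrho$ and
$\si=\si(t)=\int_0^t\langle s\rangle^{-1}ds$. The \emph{phase-corrected wave operator}
and the corrected classical profile are
\begin{equation}\label{eq:Omega}
\Omega_N(t)=e^{i\si(t)W/\hb}\CL(t)e^{-itH_N/\hb},\qquad
g(t,q,p)=h\big(t,q,p+\si(t)E(t,q)\big).
\end{equation}
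We write $\Ga_N^\CL(t)=\CL(t)\Ga_N(t)\CL(t)^*$ and
$\Ga_N^\Omega(t)=\Omega_N(t)\Ga_N\Omega_N(t)^*$. For fixed $N$, the limits
$\Ga_N^\Omega(\pm\infty)$ exist. They are the usual $N$-body Coulomb scattering states
in momentum representation (Lemma \ref{lem:Dollard}).

\begin{theorem}\label{th:large}
Let $\lambda>0$, and assume \eqref{eq:A} and \eqref{eq:B}.
\begin{enumerate}
\item The weak-$*$ limits $g(\pm\infty)=\lim_{t\to\pm\infty}g(t)$ exist in $L^\infty$.
For every $a\in C_c^1(\R^6)$,
\[
\lim_{N\to\infty}\ \sup_{-\infty\le t\le\infty}
\Big\|\mu[a]-\int a\,g(t)\Big\|_{\Ga_N^\Omega(t)}=0 .
\]
\item For every $\psi\in C^1\cap W^{1,\infty}(\R^3)$, the quantities
\[
\Big\|\frac1N\sum_j\psi\Big(\frac{x_j}{\bt}\Big)
-\int\psi\Big(\frac x{\bt}\Big)f(t)\Big\|_{\Ga_N(t)},\qquad
\Big\|\frac1N\sum_j\psi(P_j)-\int\psi(v)f(t)\Big\|_{\Ga_N(t)}
\]
tend to zero as $N\to\infty$, uniformly in $t\in\R$.
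\end{enumerate}
\end{theorem}

We obtain rates when the Vlasov density decays like a free one:
\begin{equation}\label{eq:D}\tag{\textbf{D}}
M:=\sup_{t\in\R}\bt^3\|\rho(t)\|_{L^\infty}=\sup_{t\in\R}\|\varrho(t)\|_{L^\infty}<\infty .
\end{equation}
This holds for every $f_0$ in \eqref{eq:A} if $\lambda\le\lambda_0(R_0)$
(Lemma \ref{lem:small}).

\begin{theorem}\label{th:rate}
Assume \eqref{eq:A}, \eqref{eq:B} and \eqref{eq:D}. Then $g(\pm\infty)$ are compactly
supported probability densities, and there are $C,c>0$ such that for all $N$
\begin{align}
d\big(\Ga_N^\Omega(t),g(t)\big)&\le C\ep_N^c&&(-\infty\le t\le\infty),\label{eq:rate1}\\
d\big(\Ga_N^\CL(t),h(t)\big)&\le C\ep_N^c\log^2(2+|t|)&&(t\in\R).\label{eq:rate2}
\end{align}
\end{theorem}

Let $\gamma_N(t)$ and $\gamma_N^\CL(t)$ be the one-particle density matrices of
$\Ga_N(t)$ and $\Ga_N^\CL(t)$, normalized to have trace $N$. They are unitarily
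equivalent. We write $S^\delta$ for the $\delta$-neighborhood of a set $S$.

\begin{corollary}\label{cor:trace}
In Theorem \ref{th:rate}, let $f_0=\mathbf1_S$, where $S$ is compact and
$|S^\delta\setminus S|\ls\delta$ for $\delta\le1$. Then there are $C,c>0$ such that
for all $t\in\R$
\[
\frac1N\big\|\gamma_N^\CL(t)-\Op(h(t))\big\|_{\tr}
+\frac1N\Tr\big[\gamma_N(t)(1-\gamma_N(t))\big]\le C\ep_N^c\log^2(2+|t|).
\]
\end{corollary}

So, if $\ep_N$ is a negative power of $N$, then $\gamma_N(t)$ stays close to a
projection up to times $\exp(N^{c'})$. This cannot last forever.

\begin{proposition}\label{prop:decoherence}
For fixed $N\ge2$ and any state, $\Tr\gamma_N(t)^2\to0$ as $|t|\to\infty$. Hence
$\|\gamma_N(t)-\Pi(t)\|_{\tr}\to2N$ for every family $\Pi(t)$ of rank-$N$ projections,
in particular for every Hartree--Fock evolution of a Slater determinant.
\end{proposition}

\begin{remark}
Without \eqref{eq:D}, we prove neither a rate nor that $g(\pm\infty)$ has mass one.
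Our exponents $c$ are small and not optimized. For $\lambda<0$, Proposition
\ref{prop:stability} still applies and gives the mean-field limit for
$|t|\le\ep_N^{-c}$ under \eqref{eq:D}. We claim no uniformity in time in that case.
\end{remark}

\subsection{Importance of the problem}
Dispersion and scattering for \eqref{eq:VP} are statements about $t\to\infty$. A
derivation on bounded time intervals does not tell us whether they describe a large but
finite system. Theorem \ref{th:large} shows that they do, since it makes the following
diagram commute:
\[
\begin{array}{ccccc}
\Ga_N&\xrightarrow{\ \text{solve}\ }&\Ga_N^\Omega(t)&\xrightarrow{\ t\to\infty\ }
&\Ga_N^\Omega(\infty)\\[1mm]
\big\downarrow{\scriptstyle N\to\infty}&&\big\downarrow{\scriptstyle N\to\infty}&&
\big\downarrow{\scriptstyle N\to\infty}\\[1mm]
f_0&\xrightarrow{\ \text{solve}\ }&g(t)&\xrightarrow{\ t\to\infty\ }&g(\infty).
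\end{array}
\]
The logarithmic correction in the modified scattering of \eqref{eq:VP} is thus the
mean-field limit of Dollard's phase.

\subsection{Difficulties of the problem}
In the lens frame the Hamiltonian becomes $\bt^{-2}K+\bt^{-1}W$. The coupling
$\bt^{-1}$ is not integrable, so a Gronwall argument loses at least a power of $t$.
Proposition \ref{prop:decoherence} shows that some loss is real: the fluctuations of
the field, though small, act for an infinitely long time.

The singularity cannot be set aside either. A smooth interaction with a Coulomb tail
becomes, in the lens frame, a Coulomb interaction cut off at distance $\bt^{-1}$.
Finally, asymptotic completeness for fixed $N$ \cite{Der} gives no control of the rate
of convergence in terms of $N$.

\subsection{Ideas and novelties of the proof}
\subsubsection{Review of the argument in \cite{Hadama}}
For a one-particle long-range potential $V$, Hadama multiplies the finite-time wave
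operator by a phase built from $\hb^{-1}\int_0^tV(\tau,\tau\xi)\,d\tau$, the integral
of the actual potential along free rays. This cancels the non-integrable part of the
potential. What remains is written in terms of commutators, each of which returns a
factor $\hb$. The resulting bounds are uniform in $t$ and $\hb$.

\subsubsection{Idea of this article}
We apply this idea in the $N$-particle configuration space. Integrating $W$ along free
rays gives Dollard's phase \cite{Dollard}, which we use as a multiplication operator,
following Yafaev \cite{Yafaev}. The point is that $e^{i\si W/\hb}$ preserves
antisymmetry, so the Pauli principle remains available \emph{after} the correction.

Split $W$ at a distance $r$. By the Pauli principle, the commutator of the singular
part with $\mu[a]$ is $O(\hb r^{1/4})$ in operator norm, uniformly in $N$. The phase
cancels the smooth part, up to a kinetic error of size
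$t^{-3/2}r^{-3}\log t$. Taking $r$ to be a negative power of $t$, we find that
$\Ga_N^\Omega(t)$ stabilizes at a rate independent of $N$
(Proposition \ref{prop:wave}).

It remains to reach a large time $T$. We compare the occupation numbers of coherent
states with $h$ in an $H^{-1}$ norm, inside a tube that follows the classical phase
correction, and we count the particles outside the tube. Under \eqref{eq:D} this costs
only a power of $T$ (Proposition \ref{prop:stability}).

\subsubsection{Summary of main contributions}
Our contribution is the uniformity in time, which rests on the two propositions just
described. Several tools come from earlier work. The use of trace norms of commutators
is from \cite{BPS}, and their estimation through a Gaussian decomposition of $|x|^{-1}$
is from \cite{PRSS}. Quantum empirical measures appear in \cite{GP}, and the counting
of bad particles in \cite{Pickl}. The $H^{-1}$ estimate is in the spirit of
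\cite{Loeper}, with the anisotropic $\sqrt{\log}$ weight of \cite{LaP,Iacobelli}.
Lemma \ref{lem:conformal} is the standard pseudo-conformal estimate; see \cite{IR} for
its kinetic version.

\subsection{Structure of this paper}
Section \ref{sec:pre} contains preliminaries, and Section \ref{sec:comm} the commutator
estimates. Section \ref{sec:wave} treats the corrected wave operators. The stability
estimate is proved in Section \ref{sec:stab}, and the main results in Section
\ref{sec:proof}.

\section{Preliminaries}\label{sec:pre}

\subsection{Definitions and notations}
We consider only $t\ge0$; negative times follow by complex conjugation and
$p\mapsto-p$. Implicit constants may depend on $\lambda$, $R_0$, the supremum in
\eqref{eq:B}, and a bound $M$ for $\varrho$ when one is assumed. They never depend on
$N$ or $t$. We often drop the index $N$. An unmarked norm is the operator norm.

\subsubsection{Occupation numbers}
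Let $c(z)$ be the annihilation operator of $\varphi_z$ on the fermionic Fock space, and
let $n(z)=c^*(z)c(z)$. Then $\|c(z)\|=1$ and $n(z)$ is an orthogonal projection. On
$\CH_N$ we have
\[
\mu[a]=\int a(z)n(z)\,dz,\qquad\int n(z)\,dz=1 .
\]
Also $\|\Op(a)\|\le\|a\|_\infty$, and $\Op$ preserves positivity. Since
$[n(z),c^*(z')]=\langle\varphi_z,\varphi_{z'}\rangle c^*(z)$ and
$|\langle\varphi_z,\varphi_{z'}\rangle|=e^{-|z-z'|^2/(4\hb)}$,
\begin{equation}\label{eq:overlap}
\int\big\|[n(z),c^*(z')]\big\|\,dz'\le\frac8N .
\end{equation}
We use the Pauli principle in the following form, which is a consequence of the
singular value decomposition. On antisymmetric functions of any number of particles,
\begin{equation}\label{eq:Pauli}
\Big\|\sum_jA_j\Big\|\le\|A\|_{\tr}.
\end{equation}

\subsubsection{Test functions}
For $a\in C^1(\R^6)$ set
\[
\|a\|_\sharp=\|\na_pa\|_{L^1}+\|\na_pa\|_{L^4_qL^1_p},\qquad
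\|a\|_*=\|a\|_{W^{1,\infty}}+\|a\|_\sharp .
\]
Define $d_*$ like $d$, with the supremum taken over $\|a\|_*\le1$.

\subsubsection{Regularized potentials}
For $0\le r\le1$ let
\[
w_r(x)=\frac{2\lambda}{\sqrt\pi}\int_r^\infty e^{-|x|^2/s^2}\frac{ds}{s^2},
\]
so that $w_0=w$. For $r>0$, $\widehat{w_r}(k)$ is a constant multiple of
$|k|^{-2}e^{-r^2|k|^2/4}$, and for $j=1,2$
\begin{equation}\label{eq:wr}
|\na^jw_r(x)|\ls(r+|x|)^{-1-j},\qquad \int|k|^j|\widehat{w_r}|\,dk\ls r^{-1-j},\qquad
\|\na(w-w_r)\|_{L^1}\ls r .
\end{equation}
Define $W_r$ and $E_r$ by replacing $w$ with $w_r$ in $W$ and $E$. If $\varrho\le M$ is
a probability density, then with an absolute constant $C$
\begin{equation}\label{eq:Er}
\|E_r\|_\infty+\frac{\|E-E_r\|_\infty}r+\frac{\|\na E_r\|_\infty}{\log(e/r)}
\le C\lambda(1+M).
\end{equation}
Finally, we put
\[
\mathbf E_r(q)=-\frac1N\sum_k\na w_r(q-x_k),\qquad \kappa_r=r^{1/4}+\hb^{1/2}r^{-3}.
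\]

\subsection{Basic identities}
Coherent states are mapped to coherent states by translations and by the harmonic
oscillator. Therefore
\begin{gather}
[x,\Op(a)]=i\hb\Op(\na_pa),\qquad[P,\Op(a)]=-i\hb\Op(\na_qa),\label{eq:xP}\\
e^{i\beta K/\hb}\mu[a]e^{-i\beta K/\hb}
=\mu[a(q\cos\beta+p\sin\beta,\ p\cos\beta-q\sin\beta)].\label{eq:rot}
\end{gather}
If $a=\psi(q)$, then $\Op(a)=(e^{\hb\Delta/4}\psi)(x)$, and hence
\begin{equation}\label{eq:mult}
\Big\|\mu[\psi(q)]-\frac1N\sum_j\psi(x_j)\Big\|\ls\hb^{1/2}\|\na\psi\|_\infty .
\end{equation}

A direct computation gives the equations in the lens frame:
\begin{gather}
i\hb\,\partial_t\Ga^\CL=\big[\bt^{-2}K+\bt^{-1}W,\Ga^\CL\big],\label{eq:lens}\\
\CD h=0,\qquad\CD=\partial_t+\CV\cdot\na_z,\qquad
\CV=\big(\bt^{-2}p,\ -\bt^{-2}q+\bt^{-1}E\big).\label{eq:lensVP}
\end{gather}
The group $e^{-itH_N/\hb}$ acts continuously on the form domain of $K$ \cite{RS}. By
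\eqref{eq:xP}, the observables $\mu[a]$ with $a\in W^{1,\infty}$ preserve this domain.
Commutators with $K$ and $W$ are understood as forms on it, which justifies the
differentiation of expectation values below.

\subsection{Basic estimates}

\begin{lemma}\label{lem:conformal}
Under \eqref{eq:B}, we have $\EE_{\Ga^\CL(t)}K\ls N\bt$.
\end{lemma}
\begin{proof}
The operator $\frac12P^2-|x|^{-1}$ has eigenvalues $-(2\hb^2m^2)^{-1}$ of multiplicity
$m^2$, $m\ge1$. The sum of the lowest $N$ is at least $-C\hb^{-2}N^{1/3}=-C'N$. Freezing
one particle at a time, we obtain $W\ls K+N$ on $\CH_N$. By \eqref{eq:lens},
\[
\frac d{dt}\EE_{\Ga^\CL(t)}\big(\bt^{-1}K+W\big)=-t\bt^{-3}\EE_{\Ga^\CL(t)}K\le0 .
\]
(This is the pseudo-conformal law, valid on the form domain of $K$.) Since $W\ge0$, the
claim follows.
\end{proof}

\begin{lemma}\label{lem:Dollard}
For fixed $N$, $\Omega_N(t)$ converges strongly to a unitary operator as $t\to\infty$.
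\end{lemma}
\begin{proof}
Let $H^0=\frac12\sum_jP_j^2$. The Dollard wave operator
\[
D_+=\operatorname*{s-lim}_{t\to\infty}e^{itH_N/\hb}e^{-i(tH^0+\si(t)W(P))/\hb}
\]
exists \cite{Dollard}. By the virial theorem no repulsive subsystem has a bound state,
so asymptotic completeness \cite{Der} says that $D_+$ is unitary.

Let $\mathcal F=e^{-i\pi K/(2\hb)}$, which is the semi-classical Fourier transform up
to a phase. Put $\beta=\frac\pi2-\arctan t\le1/t$. Equation \eqref{eq:lens} with $W=0$
gives $\CL(t)e^{-itH^0/\hb}=e^{i\beta K/\hb}\mathcal F$. For $\Phi\in C_c^\infty$
supported away from the collision set,
\[
\CL(t)e^{-i(tH^0+\si W(P))/\hb}\mathcal F^*\Phi=e^{i\beta K/\hb}e^{-i\si W/\hb}\Phi
=e^{-i\si W/\hb}\Phi+O_{N,\Phi}(\bs^2/t).
\]
Hence $\Omega_N(t)^*\to D_+\mathcal F^*$ strongly. The limit is unitary, so the
adjoints converge strongly too.
\end{proof}

\begin{lemma}\label{lem:tight}
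Let $\chi\in C_c^1(\R^6;[0,1])$ and $\eta=1-\mu[\chi]$. For real $a$ with $|a|\le1$,
\begin{equation}\label{eq:tail}
\|\mu[(1-\chi)a]\|_\Ga\le2(\EE_\Ga\eta)^{1/2}.
\end{equation}
If $\chi=1$ on the support of a probability density $f$, and
$\|\chi a\|_*\le A\|a\|_{W^{1,\infty}}$ for all $a$, then
$d(\Ga,f)\le3(A\,d_*(\Ga,f))^{1/2}$.
\end{lemma}
\begin{proof}
The operators $B_\pm=\mu[(1-\chi)a_\pm]$ satisfy $0\le B_\pm\le\eta\le1$. Thus
$B_\pm^2\le B_\pm\le\eta$, which gives \eqref{eq:tail}. In the second situation,
$\EE_\Ga\eta\le Ad_*$. Writing $a=\chi a+(1-\chi)a$, we get $d\le Ad_*+2(Ad_*)^{1/2}$.
It remains to note that $d\le2$.
\end{proof}

\begin{lemma}\label{lem:examples}
If $\Ga$ is a Slater determinant, then $\mu[a]$ has variance at most
$\|a\|_\infty^2/N$. For every $f_0$ in \eqref{eq:A}, there are states satisfying
\eqref{eq:B} with $\ep_N\ls N^{-1/6}$.
\end{lemma}
\begin{proof}
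In the Slater determinant of a projection $\Pi$, the variance of $\sum_jA_j$ is
$\Tr\Pi A(1-\Pi)A\le N\|A\|^2$.

Next write $\Op(f_0)=\sum_i\lambda_i|e_i\rangle\langle e_i|$, where
$0\le\lambda_i\le1$ and $\sum_i\lambda_i=N$. By \cite{Kadison}, some rank-$N$
projection on $\ell^2$ has diagonal $(\lambda_i)$. Choose $N$ indices according to its
determinantal point process, and let $\Ga_N$ be the average of the corresponding
Slater determinants of the $e_i$. The same variance formula holds for this process.
By the law of total variance, $\mu[a]$ has variance at most $2\|a\|_\infty^2/N$. The
one-particle density matrix is $\Op(f_0)$. Hence $\EE_{\Ga_N}K\ls N$ and
$\EE_{\Ga_N}\mu[a]=\int a\,e^{\hb\Delta/2}f_0$, which gives $\ep_N\ls\hb^{1/2}$.
\end{proof}

\section{Commutator estimates for the Coulomb potential}\label{sec:comm}
The goal of this section is the following estimate in operator norm.

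\begin{proposition}\label{prop:comm}
Let $\|a\|_*<\infty$ and $0<r\le1$. On $\CH_N$,
\begin{gather}
\Big\|\frac i\hb\big[W-W_r,\mu[a]\big]\Big\|\ls r^{1/4}\|a\|_\sharp,\label{eq:comm1}\\
\Big\|\frac i\hb\big[W,\mu[a]\big]-\int\na_pa(z)\cdot n(z)\mathbf E_r(q)\,dz\Big\|
\ls\kappa_r\|a\|_\sharp .\label{eq:comm2}
\end{gather}
\end{proposition}

We begin with the one-particle version.

\begin{lemma}\label{lem:one}
Uniformly in $y\in\R^3$,
\begin{gather}
\Big\|\frac i\hb\big[(w-w_r)(x-y),\Op(a)\big]\Big\|_{\tr}\ls Nr^{1/4}\|a\|_\sharp,
\label{eq:one1}\\
\Big\|\frac i\hb\big[w_r(x-y),\Op(a)\big]+\Op\big(\na w_r(q-y)\cdot\na_pa\big)\Big\|_{\tr}
\ls N\hb^{1/2}r^{-3}\|a\|_\sharp .\label{eq:one2}
\end{gather}
\end{lemma}
\begin{proof}
By translation we may take $y=0$. Write $A=\Op(a)$.

\step{Step 1: The singular part.}
For a function $u$ we have $\|u\varphi_z\|_{L^2}^2=(|u|^2*|\varphi_0|^2)(q)$. The
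inequalities of H\"older and Young therefore give
\begin{equation}\label{eq:sandwich}
\begin{aligned}
\|u_1(x)\Op(b)u_2(x)\|_{\tr}
&\le N\int|b(z)|\,\|u_1\varphi_z\|_{L^2}\|u_2\varphi_z\|_{L^2}\,dz\\
&\le N\|b\|_{L^4_qL^1_p}\|u_1\|_{L^4}\|u_2\|_{L^2}.
\end{aligned}
\end{equation}
The same holds with the roles of $u_1$ and $u_2$ exchanged. Let $Y=|x|^2/s^2$. Then
\[
[e^{-Y},A]=-\frac1{s^2}\int_0^1e^{-\theta Y}\big(x\cdot[x,A]+[x,A]\cdot x\big)
e^{-(1-\theta)Y}d\theta .
\]
We use \eqref{eq:xP} and \eqref{eq:sandwich}, placing the factor that contains $x$ in
$L^4$. Since
\[
\|s^{-2}xe^{-\theta Y}\|_{L^4}\ls s^{-1/4}\theta^{-7/8},\qquad
\|e^{-(1-\theta)Y}\|_{L^2}\ls s^{3/2}(1-\theta)^{-3/4},
\]
we obtain $\|[e^{-Y},A]\|_{\tr}\ls N\hb s^{5/4}\|a\|_\sharp$. Integrating against
$s^{-2}ds$ over $(0,r)$ proves \eqref{eq:one1}.

\step{Step 2: The smooth part.}
By \eqref{eq:xP},
\[
\frac i\hb[e^{ik\cdot x},A]=-N\int_0^1\!\!\int ik\cdot\na_pa(z)\,
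e^{i\theta k\cdot x}|\varphi_z\rangle\langle\varphi_z|e^{i(1-\theta)k\cdot x}\,dz\,d\theta .
\]
We have $\|(e^{ik\cdot x}-e^{ik\cdot q})\varphi_z\|_{L^2}\ls|k|\hb^{1/2}$. Replacing
$x$ by $q$ in both exponentials thus costs $CN\hb^{1/2}|k|^2\|\na_pa\|_{L^1}$ in trace
norm. Integrating against $\widehat{w_r}(k)$ and using \eqref{eq:wr} proves
\eqref{eq:one2}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:comm}]
We have
\[
[W,\mu[a]]=\frac1{N^2}\sum_k\sum_{j\ne k}\big[w(x_j-x_k),\Op(a)_j\big].
\]
For fixed $x_k$, an element of $\CH_N$ is antisymmetric in the remaining variables.
We may therefore apply \eqref{eq:Pauli} to the inner sum, fiberwise in $x_k$. Then
\eqref{eq:one1} gives \eqref{eq:comm1}. In the same way, \eqref{eq:one2} shows that
$\frac i\hb[W,\mu[a]]$ equals
\[
-\frac1N\sum_{j\ne k}\int\na_pa(z)\cdot\big(|\varphi_z\rangle\langle\varphi_z|\big)_j
\na w_r(q-x_k)\,dz
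\]
up to $O(\kappa_r\|a\|_\sharp)$. By \eqref{eq:Pauli}, adding the terms with $j=k$ costs
$CN^{-1}r^{-2}\|\na_pa\|_{L^1}$. This proves \eqref{eq:comm2}.
\end{proof}

\section{Uniform estimates for wave operators with phase correction}\label{sec:wave}

\subsection{Stabilization of the corrected state}
The next proposition is the heart of the paper. It requires no smallness and no
closeness to a Vlasov solution.

\begin{proposition}\label{prop:wave}
Assume the bound on $K$ in \eqref{eq:B}. Let $m\in\{1,2\}$ and $t\ge T\ge1$. For real
$a$ with $\|a\|_*\le1$,
\begin{equation}\label{eq:wave}
\big|\EE_{\Ga^\Omega(t)}\mu[a]^m-\EE_{\Ga^\Omega(T)}\mu[a]^m\big|\ls T^{-1/27}.
\end{equation}
For real $\psi$ with $\|\psi\|_{W^{1,\infty}}\le1$, let $Y(t)$ be either
$\frac1N\sum_j\psi(x_j/\bt)$ or $\frac1N\sum_j\psi(P_j)$. Then
\begin{equation}\label{eq:wave2}
\big|\EE_{\Ga(t)}Y(t)^m-\EE_{\Ga(T)}Y(T)^m\big|\ls T^{-1/2}.
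\end{equation}
\end{proposition}

\begin{proof}
\step{Step 0: The kinetic commutator.}
Let $B$ be bounded and self-adjoint on $L^2(\R^{3N})$, with
$\|[x_k,B]\|+\|[P_k,B]\|\le\alpha\hb/N$ for every $k$. We use
$[P_k^2,B]=P_k\cdot[P_k,B]+[P_k,B]\cdot P_k$ and its analogue for $x_k$. The
Cauchy--Schwarz inequality gives, for any state $\Ga$,
\begin{equation}\label{eq:kin}
\Big|\EE_\Ga\frac i\hb[K,B]\Big|\ls\alpha\big(N^{-1}\EE_\Ga K\big)^{1/2}.
\end{equation}

\step{Step 1: Regularization of the phase.}
By dyadic summation, it suffices to prove \eqref{eq:wave} for $T\le t\le2T$. Fix
$r=T^{-2/13}$ and put
\[
B=\mu[a]^m,\qquad B_s=e^{-isW_r/\hb}Be^{isW_r/\hb}.
\]
By \eqref{eq:comm1}, $\|[W-W_r,B]\|\ls\hb r^{1/4}$ on $\CH_N$. Since $W$ and $W_r$
commute, it follows that
\[
\big|\EE_{\Ga^\Omega(t)}B-\EE_{\Ga^\CL(t)}B_{\si(t)}\big|\ls\si(t)r^{1/4}.
\]

\step{Step 2: Cancellation of the long-range part.}
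Since $\si'=\bt^{-1}$, equation \eqref{eq:lens} gives
\[
\frac d{dt}\EE_{\Ga^\CL(t)}B_{\si(t)}
=\bt^{-1}\EE_{\Ga^\CL(t)}\frac i\hb[W-W_r,B_\si]
+\bt^{-2}\EE_{\Ga^\CL(t)}\frac i\hb[K,B_\si].
\]
The first term is $O(r^{1/4}/t)$.

For the second term, \eqref{eq:xP} gives $\|[x_k,B]\|+\|[P_k,B]\|\ls\hb/N$. Hence
$\|[e^{i\xi\cdot(x_k-x_l)},B]\|\ls|\xi|\hb/N$. By \eqref{eq:wr}, this implies
$\|[\na_{x_k}W_r,B]\|\ls r^{-3}\hb/N$. Therefore
\[
\|[x_k,B_\si]\|=\|[x_k,B]\|\ls\frac\hb N,\qquad
\|[P_k,B_\si]\|=\|[P_k-\si\na_{x_k}W_r,B]\|\ls\bs r^{-3}\frac\hb N .
\]
By \eqref{eq:kin} and Lemma \ref{lem:conformal}, the second term is
$O(t^{-3/2}\bs r^{-3})$. Altogether, the left side of \eqref{eq:wave} is at most
\[
C\big(r^{1/4}+T^{-1/2}r^{-3}\big)\log(2+T)\ls T^{-1/26}\log(2+T)\ls T^{-1/27}.
\]

\step{Step 3: Proof of \eqref{eq:wave2}.}
In the lens frame, the first choice of $Y(t)^m$ becomes
$B=(\frac1N\sum_j\psi(x_j))^m$. It commutes with $W$ and satisfies the hypothesis of
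Step 0 with $\alpha\ls1$. Hence $|\frac d{dt}\EE_{\Ga^\CL(t)}B|\ls\bt^{-3/2}$.

For the second choice, note that
\begin{equation}\label{eq:velocity}
\CL(t)P_j\CL(t)^*=\frac{P_j+tx_j}{\bt}=e^{i\beta K/\hb}x_je^{-i\beta K/\hb},\qquad
\beta=\frac\pi2-\arctan t\le\frac1t .
\end{equation}
This rotation conserves $K$. By \eqref{eq:kin}, it changes the expectation of $B$ by at
most $C\beta\bt^{1/2}\ls t^{-1/2}$.
\end{proof}

\subsection{The classical limit of the phase}
We next show that the many-body phase acts on a chaotic state like the classical shift
of momenta.

\begin{lemma}\label{lem:phase}
Let $\Ga$ be a state, and let $h$ be a probability density with $\varrho\le M$ and field
$E$. For $s\in\R$ put $\Ga_s=e^{isW/\hb}\Ga e^{-isW/\hb}$ and
$h_s(q,p)=h(q,p+sE(q))$. Then
\[
d_*(\Ga_s,h_s)\ls\langle s\rangle\big(d(\Ga,h)+\hb^{1/2}\big)^{1/13}.
\]
\end{lemma}
\begin{proof}
Let $\delta=d(\Ga,h)+\hb^{1/2}$, which we may assume to be at most $1$, and let
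$r=\delta^{4/13}$. For $\|a\|_*\le1$ define
\[
a_\tau(q,p)=a\big(q,p-(s-\tau)E_r(q)\big),\qquad
O(\tau)=e^{-i\tau W/\hb}\mu[a_\tau]e^{i\tau W/\hb}.
\]
Note that $\|a_\tau\|_\sharp=\|a\|_\sharp$. By \eqref{eq:comm2},
\[
O'(\tau)=e^{-i\tau W/\hb}\int\na_pa_\tau\cdot n(z)\big(E_r(q)-\mathbf E_r(q)\big)dz\;
e^{i\tau W/\hb}+O(\kappa_r).
\]
The operator $\mathbf E_r(q)$ commutes with $W$, and
$\|\mathbf E_r(q)-E_r(q)\|_\Ga\ls r^{-3}\delta$ by \eqref{eq:wr} and \eqref{eq:mult}.
Since $\|n(z)\|\le1$, we get
\[
\|O(s)-O(0)\|_\Ga\ls|s|\big(r^{1/4}+r^{-3}\delta\big).
\]
Moreover, \eqref{eq:Er} gives
\[
\Big\|O(0)-\int a_0h\Big\|_\Ga\ls\langle s\rangle\delta\log(e/r),\qquad
\Big|\int a_0h-\int ah_s\Big|\ls|s|r .
\]
Finally, $\|O(s)-\int ah_s\|_\Ga=\|\mu[a]-\int ah_s\|_{\Ga_s}$.
\end{proof}

\section{Stability estimate with polynomial growth}\label{sec:stab}
Throughout this section we assume \eqref{eq:A}. Except in Lemma \ref{lem:small}, we
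also assume that $\|\varrho(t)\|_\infty\le M$ on an interval $I=[0,T]$ or
$I=[0,\infty)$. The constants do not depend on $I$.

\subsection{A tube around the Vlasov solution}
Define the smoothed classical correction and the associated tube by
\[
b(t,q)=\int_0^tE_{1/\langle s\rangle}(s,q)\frac{ds}{\langle s\rangle},\qquad
\CT(t)=\big\{|q|^2+|p-b(t,q)|^2\le R^2\big\}.
\]
The volume of $\CT(t)$ and the volumes of its sections at fixed $q$ are bounded in
terms of $R$.

\begin{lemma}\label{lem:tube}
There are $R\ge R_0$, depending only on $R_0$ and an upper bound for $\lambda(1+M)$,
and functions $\chi,\tilde\chi\in C^1(I\times\R^6;[0,1])$ with the following
properties.
\begin{enumerate}
\item $\chi=1$ on $\supp h(t)$, $\tilde\chi=1$ on $\supp\chi(t)$, and
$\supp\tilde\chi(t)\subset\CT(t)$.
\item We have
\begin{gather*}
0\le\CD\chi\ls\bt^{-1}\sqrt{1-\chi},\qquad|\na_p\chi|\ls\sqrt{1-\chi},\\
|\na_p\tilde\chi|\ls1,\qquad|\na_q\chi|+|\na_q\tilde\chi|\ls\bs^2 .
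\end{gather*}
\item The supports of $g(t)$, $t\in I$, lie in a fixed ball.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:Er}, $|b|\ls\bs$ and $|\na_qb|\ls\bs^2$. For $\zeta=(q,p-b(t,q))$ we
compute
\[
\CD\zeta=\Big(\frac p{\bt^2},\ -\frac{q+p\cdot\na_qb}{\bt^2}
+\frac{E-E_{1/\bt}}{\bt}\Big).
\]
Hence $|\CD\zeta|\le C_1\bt^{-3/2}\langle\zeta\rangle$, where $C_1$ depends only on an
upper bound for $\lambda(1+M)$. The function
\[
\theta=\log\langle\zeta\rangle-C_1\int_0^t\langle s\rangle^{-3/2}ds
\]
satisfies $-2C_1\bt^{-3/2}\le\CD\theta\le0$. In particular,
$\theta\le\log\langle R_0\rangle$ on $\supp h(t)$.

Let $\chi_0$ be smooth and nonincreasing, equal to $1$ on
$(-\infty,\log\langle R_0\rangle]$ and to $0$ on $[\log\langle R_0\rangle+1,\infty)$.
Then $|\chi_0'|^2\le2\|\chi_0''\|_\infty(1-\chi_0)$. The functions $\chi=\chi_0(\theta)$
and $\tilde\chi=\chi_0(\theta-1)$ satisfy (1) and (2).

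On $\supp h(t)$ we have $|p|\ls\bs$. So the position $q$ of a characteristic in the
support moves by at most $C\langle s\rangle^{-1/2}$ after time $s$. For $s\le t$,
\eqref{eq:wr} and \eqref{eq:Er} then give
\[
\|E(t)-E(s)\|_\infty\ls r+r^{-3}\langle s\rangle^{-1/2}.
\]
We take $r=\langle s\rangle^{-1/8}$ and integrate against $\langle s\rangle^{-1}ds$.
This yields $|b(t,q)-\si(t)E(t,q)|\ls1$, and (3) follows from (1).
\end{proof}

\begin{lemma}\label{lem:small}
There is $\lambda_0=\lambda_0(R_0)>0$ such that \eqref{eq:D} holds for
$\lambda\le\lambda_0$.
\end{lemma}
\begin{proof}
Let $R$ be the radius in Lemma \ref{lem:tube} for the bound $\lambda(1+M)\le1$. Set
$M=\frac{4\pi}3(2R)^3$ and $\lambda_0=(1+M)^{-1}$. Since $h\le1$, we have
$\varrho(0)\le M$. Suppose that the maximal interval $[0,T]$ on which $\varrho\le M$ is
bounded. Then $\supp h(T)\subset\CT(T)$. By continuity of the flow,
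$\supp h(t)\subset\{|p-b(T,q)|\le2R\}$ for $t$ slightly larger than $T$. Thus
$\varrho(t)\le M$ for these $t$, a contradiction.
\end{proof}

\subsection{Key a priori estimate}

\begin{proposition}\label{prop:stability}
Let $\Ga$ be a state with $\EE_\Ga K<\infty$, and let $\ep=d(\Ga,f_0)+\hb$. There is
$C=C(\lambda,R_0,M)$ such that
\[
d\big(\Ga^\CL(t),h(t)\big)\le C\bt^C\ep^{1/400}\qquad(t\in I).
\]
This holds for either sign of $\lambda$.
\end{proposition}

\begin{proof}
The sign of $\lambda$ plays no role in Section \ref{sec:comm}, in Lemma
\ref{lem:tube}, or below.

\step{Step 0: Setup of the proof.}
We may assume $\ep\le1$. Fix
\[
r=\ep^{2/13},\qquad\ell=\ep^{1/182},\qquad L=\log(e/r),
\]
so that $\kappa_r\ls\ep^{1/26}=\ell^7$. Put $\Lambda(t)=\sqrt L\,\bs^2$ and
$\omega(t)=\bt^{-1}\bs^{-2}$. Then $\int_0^\infty\omega=\pi/2$ and
\begin{equation}\label{eq:Lambda}
0\le\frac{\Lambda'}\Lambda\le\frac1{\bt},\qquad
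\frac\Lambda{\bt^2}+\frac L{\Lambda\bt}\ls\sqrt L\,\omega .
\end{equation}

Write $\EE=\EE_{\Ga^\CL(t)}$ and $(B,B')=\EE(B^*B')$. We regard operator-valued
functions of $z$ as functions with values in the Hilbert space defined by this
semi-inner product. Their $L^2$ norms are understood in this sense. Left
multiplication by $n(z)$ is a contraction on this space. Let
\[
\mathcal M=1-\Lambda^{-2}\Delta_q-\Delta_p,\qquad
\|u\|_{\pm1}=\|\mathcal M^{\pm1/2}u\|_{L^2}.
\]
The Green function $G_0$ of $\mathcal M$ satisfies
$\|G_0\|_{L^1}+\|\na_pG_0\|_{L^1}\ls1$. Let $\phi_\ell$ be an even, nonnegative
$C_c^\infty$ mollifier at scale $\ell$, and put $G=\phi_\ell*\phi_\ell*G_0$.

With $\chi$ from Lemma \ref{lem:tube}, define the self-adjoint operators
\begin{gather*}
\nu(z)=\chi(z)n(z)-h(z),\qquad\eta=\int(1-\chi)n\,dz=1-\mu[\chi],\\
u=G_0*\phi_\ell*\nu,\qquad U=\phi_\ell*u=G*\nu .
\end{gather*}
The function $\nu$ is supported in $\CT(t)$, and $\|\nu(z)\|\le1$ on the whole Fock
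space. Our functional is
\[
Q=Q_1+\EE\eta,\qquad
Q_1=\|\phi_\ell*\nu\|_{-1}^2=\|u\|_1^2=\iint G(z-z')\big(\nu(z),\nu(z')\big)\,dz\,dz' .
\]
Since $\|\nu\|_{L^2}\ls1$, we have $Q\ls1$, and Plancherel's theorem gives
\begin{equation}\label{eq:nu}
\|U\|_1\le Q_1^{1/2},\qquad\|\nu\|_{-1}\le Q_1^{1/2}+C\ell\Lambda .
\end{equation}

\step{Step 1: The equation for $\nu$.}
For an observable $B(t)$ let
$\dot B=\partial_tB+\frac i\hb[\bt^{-2}K+\bt^{-1}W,B]$. This is a derivation, and
$\frac d{dt}\EE B=\EE\dot B$. Define
\begin{gather*}
F_1(q)=-\int\na w_r(q-q')\nu(z')\,dz',\\
F_2(q)=-\int\na w_r(q-q')(1-\chi(z'))n(z')\,dz',
\end{gather*}
and $F=F_1+F_2$. By \eqref{eq:mult} and \eqref{eq:Er},
$\|\mathbf E_r(q)-E(q)-F(q)\|\ls\kappa_r$. Combining \eqref{eq:rot} and
\eqref{eq:comm2}, we obtain for compactly supported $a(t,z)\in C^1$
\begin{equation}\label{eq:Klim}
\dot\mu[a]=\mu[\CD a]+\bt^{-1}\int\na_pa\cdot n(z)F(q)\,dz+O(\kappa_r\|a\|_\sharp).
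\end{equation}
Here and in the next formula, the error is measured in operator norm.

Let $\CV_r$ be $\CV$ with $E$ replaced by $E_r$, and write $\nu[a]=\int a\nu\,dz$. For
time-independent $a$, we apply \eqref{eq:Klim} to $\chi a$ and subtract the weak form
of \eqref{eq:lensVP}. This gives
\begin{equation}\label{eq:nudot}
\begin{aligned}
\dot\nu[a]={}&\int(\CV_r\cdot\na a)\nu\,dz+\int a(\CD\chi)n\,dz
+\bt^{-1}\int\na_p(\chi a)\cdot nF\,dz\\
&+O\big(\kappa_r(\|a\|_\infty+\|\na_pa\|_\infty)\big).
\end{aligned}
\end{equation}
We take $a=G(\cdot-z')$, for which $\|a\|_\infty+\|\na_pa\|_\infty\ls\ell^{-6}$. We then
pair with $\nu(z')$ and integrate over $z'\in\CT(t)$. By \eqref{eq:Lambda}, the time
dependence of $\mathcal M$ contributes at most $2\bt^{-1}Q_1$. Therefore
\begin{equation}\label{eq:Q1}
Q_1'\le2\bt^{-1}Q_1+2\operatorname{Re}\big(\mathcal A+\mathcal B+\bt^{-1}\mathcal C\big)
+C\ell,
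\end{equation}
where
\[
\mathcal A=\int(\CV_r\cdot\na U,\nu)\,dz,\quad
\mathcal B=\int(U,(\CD\chi)n)\,dz,\quad
\mathcal C=\int\big(\na_p(\chi U),nF\big)\,dz .
\]
Since $\CD\chi\ge0$, formula \eqref{eq:Klim} with $a=\chi$ also gives
\begin{equation}\label{eq:eta}
(\EE\eta)'\le\bt^{-1}|\mathcal C'|+C\ell,\qquad
\mathcal C'=\int\na_p\chi\cdot\EE(nF)\,dz .
\end{equation}

\step{Step 2: The transport terms.}
\sub{Estimate of $\mathcal A$.}
We have $\|\na\CV_r\|_\infty\ls L\bt^{-1}$. Hence $\phi_\ell*(\CV_r\nu)$ differs from
$\CV_r(\phi_\ell*\nu)=\CV_r\mathcal Mu$ by $O(\ell L\bt^{-1})$ in $L^2$. Since
$\|\na u\|_{L^2}\ls\Lambda$,
\[
\mathcal A=\int(\CV_r\cdot\na u,\mathcal Mu)\,dz+O(\ell L^{3/2}).
\]
In the variables $(\Lambda q,p)$, the operator $\mathcal M$ is $1-\Delta$. The rescaled
vector field $\widetilde\CV$ is divergence free, and
$\|\na\widetilde\CV\|_\infty\ls\sqrt L\,\omega$ by \eqref{eq:Er} and \eqref{eq:Lambda}.
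We may integrate by parts because $u$ decays exponentially. The real part of the
integrand is then replaced by
$\sum_{i,j}\partial_i\widetilde\CV_j\operatorname{Re}(\partial_ju,\partial_iu)$, with
derivatives in the new variables. Thus
\[
|\operatorname{Re}\mathcal A|\ls\sqrt L\,\omega\,Q_1+\ell L^{3/2}.
\]

\sub{Estimate of $\mathcal B$.}
Since $n(z)$ is a projection,
\begin{equation}\label{eq:layer}
\|\sqrt{1-\chi}\,n\|_{L^2}^2=\int(1-\chi)\EE n\,dz=\EE\eta .
\end{equation}
By Lemma \ref{lem:tube} and \eqref{eq:nu}, $|\mathcal B|\ls\bt^{-1}Q$.

\step{Step 3: The field of the particles inside the tube.}
We claim that
\begin{equation}\label{eq:F1}
\|F_1\|_{L^2_q}\ls\|\nu\|_{-1}.
\end{equation}
Let $\Xi(q)$ be a Hilbert-space-valued vector field with $\|\Xi\|_{L^2}=1$, and put
$\psi=\operatorname{div}(w_r*\Xi)$. The theorems of Plancherel and Sobolev give
$\|\na\psi\|_{L^2}+\|\psi\|_{L^6}\ls1$. The tube has bounded sections and a bounded
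projection onto the $q$ variable, and $|\na_q\tilde\chi|\ls\Lambda$. Therefore
$\|\tilde\chi\psi\|_1\ls1$. As
\[
\Big|\int(\Xi,F_1)\,dq\Big|=\Big|\int(\tilde\chi\psi,\nu)\,dz\Big|,
\]
the claim follows by duality.

Again because the sections are bounded, $\|F_1\|_{L^2(\CT(t))}\ls\|F_1\|_{L^2_q}$.
Moreover, $\|\na_p(\chi U)\|_{L^2}\ls Q_1^{1/2}$ by \eqref{eq:nu}, and
$\|(\na_p\chi)n\|_{L^2}\ls(\EE\eta)^{1/2}$ by \eqref{eq:layer}. So $F_1$ contributes at
most
\[
CQ^{1/2}(Q_1^{1/2}+\ell\Lambda)\ls Q+\ell\Lambda
\]
to $|\mathcal C|+|\mathcal C'|$.

\step{Step 4: The field of the particles outside the tube.}
The contributions of $F_2$ to $\mathcal C$ and $\mathcal C'$ both have the form
\[
-\int_{\CT(t)}\!\int\na w_r(q-q')(1-\chi(z'))\cdot\EE\big(B(z)n(z')\big)\,dz'\,dz,
\]
with $B=\na_p(\chi U)\,n$ or $B=(\na_p\chi)\,n$. We have
$\|G\|_{L^1}+\|\na_pG\|_{L^1}\ls1$. Together with \eqref{eq:overlap}, this shows that on
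the Fock space
\[
\|B(z)\|\ls1,\qquad\int\big\|[B(z),c^*(z')]\big\|\,dz'\ls\frac1N .
\]
Now write
\[
B(z)n(z')=c^*(z')B(z)c(z')+[B(z),c^*(z')]c(z').
\]
The expectation of the first term is at most $C\,\EE n(z')$ in modulus. Also,
\[
\sup_{q'}\int_{\CT(t)}|\na w_r(q-q')|\,dz\ls1,\qquad|\na w_r|\ls r^{-2}.
\]
So $F_2$ contributes at most $C(\EE\eta+r^{-2}N^{-1})\ls Q+\ell$.

\step{Step 5: Conclusion.}
We insert Steps 2--4 into \eqref{eq:Q1} and \eqref{eq:eta}, and find
\[
Q'\le C\big(\bt^{-1}+\sqrt L\,\omega\big)Q+C\ell L^{3/2}.
\]
At $t=0$, the definition of $d$ gives $\EE\eta\ls\ep$ and
$Q_1\le\|\phi_\ell*\nu\|_{L^2}^2\ls\ell^{-14}\ep^2$. Hence $Q(0)\ls\ell$. Since
$L\ls\log(e/\ep)$, Gronwall's inequality yields
\[
Q(t)\ls\bt^Ce^{C\sqrt L}L^{3/2}\ell\ls\bt^C\ep^{1/200}.
\]
Finally, let $\|a\|_{W^{1,\infty}}\le1$. Then $\|\tilde\chi a\|_1\ls1$ and
\[
\mu[a]-\int ah=\nu[\tilde\chi a]+\mu[(1-\chi)a].
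\]
By \eqref{eq:nu} and \eqref{eq:tail}, $d(\Ga^\CL(t),h(t))\ls Q^{1/2}+\ell\Lambda$.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

\subsection{Exchange of the two limits}

\begin{lemma}\label{lem:exchange}
Let $X_N(t)$ be self-adjoint operators of norm at most $1$, and let
$\xi(t)\in[-1,1]$. Put $e_N(t)=\|X_N(t)-\xi(t)\|_{\Ga_N}$. Suppose that $e_N(t)\to0$
for each $t$, and that
\[
|\EE_{\Ga_N}(X_N(t)^m-X_N(T)^m)|\ls T^{-1/27}\qquad(m=1,2,\ t\ge T\ge1).
\]
Then, for $t\ge T\ge1$,
\[
|\xi(t)-\xi(T)|\ls T^{-1/27},\qquad e_N(t)\le e_N(T)+CT^{-1/54}.
\]
\end{lemma}
\begin{proof}
The first bound follows by letting $N\to\infty$ with $m=1$. The second then follows
from $e_N^2=\EE_{\Ga_N}X_N^2-2\xi\,\EE_{\Ga_N}X_N+\xi^2$.
\end{proof}

\subsection{Proof of Theorem \ref{th:large}}
The density $\varrho$ is bounded on each interval $[0,T]$. By Proposition
\ref{prop:stability} and Lemma \ref{lem:phase}, both $d(\Ga_N^\CL(t),h(t))$ and
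$d_*(\Ga_N^\Omega(t),g(t))$ tend to zero uniformly on $[0,T]$.

For real $a$ with $\|a\|_*\le1$, take
\begin{equation}\label{eq:choice}
X_N(t)=\Omega_N(t)^*\mu[a]\Omega_N(t),\qquad\xi(t)=\int a\,g(t).
\end{equation}
By \eqref{eq:wave}, Lemma \ref{lem:exchange} applies. Its first conclusion and the
bound $0\le g\le1$ give the weak-$*$ limit $g(\infty)$. Its second conclusion gives
\[
\limsup_{N\to\infty}\ \sup_{t\ge0}e_N(t)\ls T^{-1/54}
\]
for every $T\ge1$. For compactly supported $a$, we have $e_N(t)\to e_N(\infty)$ by Lemma
\ref{lem:Dollard}. This proves (1).

For (2), convergence on $[0,T]$ follows from the convergence of
$d(\Ga_N^\CL(t),h(t))$, by \eqref{eq:mult}, \eqref{eq:rot} and \eqref{eq:velocity}. We
conclude as before, using \eqref{eq:wave2} in Lemma \ref{lem:exchange}. \qed

\subsection{Proof of Theorem \ref{th:rate}}
We may assume $\ep_N\le1$. Under \eqref{eq:D}, Proposition \ref{prop:stability} holds
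on $[0,\infty)$. With Lemma \ref{lem:phase} it gives, for some $C_2\ge1$,
\[
d_*(\Ga_N^\Omega(t),g(t))\ls\bt^{C_2}\ep_N^{1/5200}.
\]
We apply Lemma \ref{lem:exchange} to \eqref{eq:choice}, with constants uniform in
$\|a\|_*\le1$. For every $T\ge1$ we obtain
\[
\sup_{t\ge0}d_*(\Ga_N^\Omega(t),g(t))\ls T^{C_2}\ep_N^{1/5200}+T^{-1/54}.
\]
Choosing $T$ with $T^{C_2}=\ep_N^{-1/10400}$ bounds the right side by $C\ep_N^{c_1}$,
for some $c_1>0$.

By Lemma \ref{lem:tube} (3), a fixed cutoff equals $1$ on the supports of all the
$g(t)$. Lemma \ref{lem:tight} now gives \eqref{eq:rate1} for finite $t$. The common
compact support also shows that $g(\infty)$ has mass one, and that
$\int ag(t)\to\int ag(\infty)$ for all bounded $a$. By Lemma \ref{lem:Dollard},
\eqref{eq:rate1} extends to $t=\infty$.

Finally, $g(t)$ and $h(t)$ have the same spatial density. We apply Lemma
\ref{lem:phase} to $(\Ga_N^\Omega(t),g(t))$ with $s=-\si(t)$, and get
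\[
d_*(\Ga_N^\CL(t),h(t))\ls\bs\,\ep_N^{c_2}
\]
for some $c_2>0$. The cutoff $\chi(t)$ of Lemma \ref{lem:tube} satisfies the hypothesis
of Lemma \ref{lem:tight} with $A\ls\bs^2$. This proves \eqref{eq:rate2}. \qed

\subsection{Proof of Corollary \ref{cor:trace}}
We have $h(t)=\mathbf1_{S_t}$, where $S_t$ is the image of $S$ under the flow of $\CV$.

\step{Step 1: The boundary layer of $S_t$.}
Consider two characteristics at distance at most $\delta\le1$ at time $t$. Put
$L=\log(e/\delta)$, and define $\Lambda$ and $\omega$ as in \eqref{eq:Lambda}. By
\eqref{eq:Er}, $|E(s,q)-E(s,q')|\ls L|q-q'|+\delta$. Hence $D=\Lambda|q-q'|+|p-p'|$
satisfies
\[
|D'(s)|\le\Big(\frac{\Lambda'}\Lambda+C\sqrt L\,\omega\Big)D
+\frac{C\delta}{\langle s\rangle}.
\]
Integrating backwards from $t$, we get
\[
D(0)\ls\bs^4\sqrt L\,e^{C\sqrt L}\delta\le C_3\bs^4\delta^{1/2}=:\delta' .
\]
The flow preserves measure, so
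$|S_t^\delta\setminus S_t|\le|S^{\delta'}\setminus S|\ls\delta'$ whenever $\delta'\le1$.

\step{Step 2: The trace norm.}
Let $\gamma=\gamma_N^\CL(t)$ and $A=\Op(h(t))$. Both lie between $0$ and $1$ and have
trace $N$. Put
\[
\alpha=1-\frac1N\Tr\gamma A=1-\int_{S_t}\EE_{\Ga^\CL(t)}n(z)\,dz\in[0,1].
\]
We test \eqref{eq:rate2} with a cutoff that equals $1$ on $S_t$ and is supported in
$S_t^\delta$. Since $n(z)\le1$, this gives
\[
\alpha\ls\delta^{-1}\bs^2\ep_N^c+\bs^4\delta^{1/2};
\]
the bound is trivial if $\delta'>1$. With $\delta=\ep_N^{2c/3}$, we obtain
$\alpha\ls\bs^4\ep_N^{c/3}$.

Now $\gamma-A=\gamma(1-A)-(1-\gamma)A$, and
$\Tr\gamma(1-A)=\Tr(1-\gamma)A=N\alpha$. The Cauchy--Schwarz inequality gives
\[
\|\gamma-A\|_{\tr}\le2N\sqrt\alpha,\qquad\Tr\gamma^2\ge N(1-\alpha)^2 .
\]
This proves the corollary, with a smaller $c$. \qed

\subsection{Proof of Proposition \ref{prop:decoherence}}
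By spectral decomposition and dominated convergence, it suffices to treat a pure state
$\Psi$. By Lemma \ref{lem:Dollard}, there is $\Phi_+\in\CH_N$ such that
\[
\CL(t)e^{-itH_N/\hb}\Psi-e^{-i\si W/\hb}\Phi_+\to0 .
\]
The one-particle density matrix of $e^{-i\si W/\hb}\Phi_+$ has the kernel
\begin{gather*}
N\int e^{-i\si\Theta(y)/\hb}\,\Phi_+(x,y)\overline{\Phi_+(x',y)}\,dy,\\
\Theta(y)=\frac1N\sum_{k=2}^N\big(w(x-y_k)-w(x'-y_k)\big).
\end{gather*}
For $x\ne x'$, the function $\Theta$ is real analytic and nonconstant on a connected
open set of full measure. So $\na\Theta\ne0$ almost everywhere, and $\Theta$ pushes
absolutely continuous measures forward to absolutely continuous measures. By the
Riemann--Lebesgue lemma, the kernel tends to zero for almost every $(x,x')$ as
$\si\to\infty$. It is dominated by
$N\|\Phi_+(x,\cdot)\|_{L^2}\|\Phi_+(x',\cdot)\|_{L^2}$, which belongs to $L^2(\R^6)$.
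Hence $\Tr\gamma_N(t)^2\to0$.

For a rank-$N$ projection $\Pi$, we have
$\Tr\gamma_N\Pi\le(N\Tr\gamma_N^2)^{1/2}$. Therefore
\[
2N\ge\|\gamma_N-\Pi\|_{\tr}\ge\Tr\big[(\Pi-\gamma_N)(2\Pi-1)\big]
=2N-2\Tr\gamma_N\Pi\to2N .
\]
This completes the proof. \qed

\begin{thebibliography}{99}
\bibitem{BD} C. Bardos and P. Degond, \emph{Global existence for the Vlasov--Poisson
equation in 3 space variables with small initial data}, Ann. Inst. H. Poincar\'e Anal.
Non Lin\'eaire 2 (1985).
\bibitem{BJPSS} N. Benedikter, V. Jak\v si\'c, M. Porta, C. Saffirio and B. Schlein,
\emph{Mean-field evolution of fermionic mixed states}, Comm. Pure Appl. Math. 69 (2016).
\bibitem{BPS} N. Benedikter, M. Porta and B. Schlein, \emph{Mean-field evolution of
fermionic systems}, Comm. Math. Phys. 331 (2014).
\bibitem{CLL} L. Chen, J. Lee and M. Liew, \emph{Convergence towards the
Vlasov--Poisson equation from the $N$-fermionic Schr\"odinger equation}, Ann. Henri
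Poincar\'e 23 (2022).
\bibitem{CK} S.-H. Choi and S. Kwon, \emph{Modified scattering for the Vlasov--Poisson
system}, Nonlinearity 29 (2016).
\bibitem{CLS} J. Chong, L. Lafleche and C. Saffirio, \emph{From many-body quantum
dynamics to the Hartree--Fock and Vlasov equations with singular potentials}, J. Eur.
Math. Soc. 26 (2024).
\bibitem{Der} J. Derezi\'nski, \emph{Asymptotic completeness of long-range $N$-body
quantum systems}, Ann. of Math. 138 (1993).
\bibitem{DL} C. Dietze and J. Lee, \emph{Uniform in time convergence to Bose--Einstein
condensation for a weakly interacting Bose gas with an external potential}, in Quantum
Mathematics II, Springer, 2023.
\bibitem{Dollard} J. D. Dollard, \emph{Asymptotic convergence and the Coulomb
interaction}, J. Math. Phys. 5 (1964).
\bibitem{EESY} A. Elgart, L. Erd\H os, B. Schlein and H.-T. Yau, \emph{Nonlinear
Hartree equation as the mean field limit of weakly coupled fermions}, J. Math. Pures
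Appl. 83 (2004).
\bibitem{GP} F. Golse and T. Paul, \emph{Empirical measures and quantum mechanics:
applications to the mean-field limit}, Comm. Math. Phys. 369 (2019).
\bibitem{Hadama} S. Hadama, \emph{Uniform dispersive estimates for the semi-classical
Hartree equation with long-range interaction}, arXiv preprint, July 2025.
\bibitem{HH} S. Hadama and Y. Hong, \emph{Semi-classical limit of quantum scattering
states for the nonlinear Hartree equation}, arXiv preprint, 2025.
\bibitem{Iacobelli} M. Iacobelli, \emph{A new perspective on Wasserstein distances for
kinetic problems}, Arch. Ration. Mech. Anal. 244 (2022).
\bibitem{IR} R. Illner and G. Rein, \emph{Time decay of the solutions of the
Vlasov--Poisson system in the plasma physical case}, Math. Methods Appl. Sci. 19 (1996).
\bibitem{IPWW} A. Ionescu, B. Pausader, X. Wang and K. Widmayer, \emph{On the asymptotic
behavior of solutions to the Vlasov--Poisson system}, Int. Math. Res. Not. (2022).
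\bibitem{Kadison} R. V. Kadison, \emph{The Pythagorean theorem II. The infinite discrete
case}, Proc. Natl. Acad. Sci. USA 99 (2002).
\bibitem{KLYY} M. Kawamoto, J. Lee, C. Yang and C. You, \emph{Modified scattering for
infinite-rank Hartree--Fock equations}, arXiv:2610.38676.
\bibitem{LaP} D. Lazarovici and P. Pickl, \emph{A mean field limit for the
Vlasov--Poisson system}, Arch. Ration. Mech. Anal. 225 (2017).
\bibitem{LP} P.-L. Lions and B. Perthame, \emph{Propagation of moments and regularity
for the 3-dimensional Vlasov--Poisson system}, Invent. Math. 105 (1991).
\bibitem{Loeper} G. Loeper, \emph{Uniqueness of the solution to the Vlasov--Poisson
system with bounded density}, J. Math. Pures Appl. 86 (2006).
\bibitem{NS} H. Narnhofer and G. L. Sewell, \emph{Vlasov hydrodynamics of a quantum
mechanical model}, Comm. Math. Phys. 79 (1981).
\bibitem{Pickl} P. Pickl, \emph{A simple derivation of mean field limits for quantum
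systems}, Lett. Math. Phys. 97 (2011).
\bibitem{PRSS} M. Porta, S. Rademacher, C. Saffirio and B. Schlein, \emph{Mean field
evolution of fermions with Coulomb interaction}, J. Stat. Phys. 166 (2017).
\bibitem{RS} C. Radin and B. Simon, \emph{Invariant domains for the time-dependent
Schr\"odinger equation}, J. Differential Equations 29 (1978).
\bibitem{Smith} M. Smith, \emph{The semiclassical limit from Hartree to Vlasov at
positive density: strong uniform-in-time convergence and scattering}, arXiv:2607.22490.
\bibitem{Spohn} H. Spohn, \emph{On the Vlasov hierarchy}, Math. Methods Appl. Sci. 3
(1981).
\bibitem{Strong} \emph{Strong semiclassical limit of the scattering states for the
Hartree equation}, arXiv:2612.11215.
\bibitem{Tao} T. Tao, \emph{A pseudoconformal compactification of the nonlinear
Schr\"odinger equation and applications}, New York J. Math. 15 (2009).
\bibitem{Yafaev} D. R. Yafaev, \emph{Wave operators for the Schr\"odinger equation},
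Theoret. and Math. Phys. 45 (1980).
\end{thebibliography}
\end{document}
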